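\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\title{A sampling local lemma for weakly interacting quantum systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a quantum circuit on a graph of bounded degree, applied to a product state. Suppose that, for every site, the distances from the identity of the two-site gates acting there add up to at most a small constant. We give a polynomial-time classical algorithm that samples the outcomes of any product measurement of the output, to inverse-polynomial error in total variation. The depth and the single-site gates are unrestricted, and the measurement may be adaptive. Up to the value of the constant, the condition is necessary unless $\mathrm{BQP}=\mathrm{BPP}$.

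It follows that Hamiltonian dynamics on a graph of degree $\Delta$ can be sampled classically up to time $\Omega(1/\Delta)$, independently of the number of sites. We also sample the ground state, and the Gibbs states at all temperatures, of any weak perturbation of a gapped non-interacting Hamiltonian. The proof adapts the signed flows that Jain, Mizgerd, and Pham used to sample under the Lov\'asz Local Lemma.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Sampling the outcome of a measurement is the basic task on which quantum systems are expected to outperform classical computers. We study it in the following setting. Let $G$ be a graph on $V=[n]$ of maximum degree at most $\Delta$, where $\Delta\ge2$. Each site carries a copy of $\mathbb C^q$ with $q\ge2$, and we write $\cH_U=(\mathbb C^q)^{\otimes U}$ for $U\subseteq V$. An \emph{adaptive product measurement} measures the sites $1,\dots,n$ in turn, each in an orthonormal basis that may depend on the earlier outcomes. Given a description of a state and of such a measurement, we want a random string in $[q]^V$ whose law is within total variation distance $\delta$ of the law of the outcomes.

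This is hard for very simple states. Evolving a product state for constant time under an Ising interaction on the square lattice produces the cluster state, on which adaptive measurements perform universal quantum computation \cite{RB}. Even fixed measurements after constant time are hard to sample, under complexity-theoretic conjectures \cite{BHSRE}. It is natural to ask whether the hardness sets in only after a positive time. That is, \emph{is there a constant $t_*>0$, independent of $n$, such that every local Hamiltonian evolution of duration at most $t_*$ can be sampled classically in polynomial time?} The same question can be asked about ground states, with the coupling strength in place of the time. For random circuits, a transition of this kind is supported by numerics and by arguments from statistical mechanics \cite{NLDBH,BBA}.

The corresponding counting problems are well understood. Wild and Alhambra \cite{WA} approximate local expectation values and the Loschmidt echo at short times. Mann and Minko \cite{MM} approximate the amplitude $\bra{0^n}U\ket{0^n}$ when the gates of $U$ are close to the identity. Bravyi, DiVincenzo, and Loss \cite{BDL} compute ground energies and correlations of weakly interacting spins, and Helmuth and Mann \cite{HM} approximate low-temperature partition functions. All of these algorithms rest on convergent expansions with signed or complex terms. The usual reduction from sampling to counting does not apply to them. It conditions on outcomes, and an outcome that is unlikely in the unperturbed state destroys the convergence.

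Sampling algorithms have therefore needed further hypotheses. There are results for commuting gates with noise or restricted measurements \cite{FT,AGJTV}, and for shallow circuits that have an outcome of inverse-polynomial probability \cite{BGL24}. Gibbs states can be sampled at high temperature \cite{YL,BLMT}, and when the coupling is small in terms of the temperature \cite{MW}. To our knowledge, the question above has remained open both for dynamics and for ground states.

\subsection{Our results}

We answer both questions affirmatively. The main theorem has the form of a local lemma, since its hypothesis bounds only the total strength of the interactions at each site.

\begin{theorem}\label{thm:main}
Let $\Psi=A_m\cdots A_1\bigotimes_{v}\phi_v$, where the $\phi_v$ are unit vectors. Each gate $A_g$ is either a single-site unitary or an arbitrary operator on a connected set $X_g$ of at least two sites. Suppose that the gates of the second kind satisfy
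\begin{equation}\label{eq:main}
\sum_{g:\,v\in X_g}(32q)^{|X_g|}\,\norm{A_g-\Id}\le1\qquad(v\in V).
\end{equation}
Then $\Psi\ne0$. For every adaptive product measurement and every $0<\delta\le1$, a randomized classical algorithm samples the outcome of measuring $\Psi/\norm\Psi$ to within total variation distance $\delta$. Its running time is
\begin{equation}\label{eq:time}
I^{O(1)}\,(2n/\delta)^{O(\log^2(q\Delta))},
\end{equation}
where $I$ is the size of the input.
\end{theorem}

For two-qubit gates, \eqref{eq:main} asks that the sum of $\norm{A_g-\Id}$ at each qubit be at most $1/4096$. The cluster state is prepared with this sum at most $8$. Hence the condition is optimal up to a constant factor, unless $\mathrm{BQP}=\mathrm{BPP}$.

\begin{corollary}\label{cor:dynamics}
Let $H=\sum_vh_v+\sum_{e\in E(G)}h_e$, where $\norm{h_e}\le1$ and the single-site terms are arbitrary. If
\[
|t|\le\frac1{1024\,q^2\Delta},
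\]
then every adaptive product measurement of $e^{-itH}\bigotimes_v\phi_v$ can be sampled to within $\delta$ in time \eqref{eq:time}.
\end{corollary}

The gates in Theorem~\ref{thm:main} need not be unitary. This lets us treat equilibrium states as well.

\begin{theorem}\label{thm:gibbs}
For every $q$ there is $\Lambda=\Lambda(q)$ with the following property. Let $H=\sum_vh_v+\sum_XV_X$, where each $h_v$ has a unique ground state and a spectral gap of at least $1$, and the Hermitian operators $V_X$ act on connected sets $X$ of at least two sites. Suppose that
\[
\sum_{X\ni v}\Lambda^{|X|}\norm{V_X}\le1\qquad(v\in V).
\]
Then, for every $\beta\in[0,\infty]$, every adaptive product measurement of $e^{-\beta H}/\operatorname{tr}e^{-\beta H}$ can be sampled to within $\delta$ in time \eqref{eq:time}. The case $\beta=\infty$ is the ground state.
\end{theorem}

In particular, none of these states is a universal resource for measurement-based computation, unless $\mathrm{BQP}=\mathrm{BPP}$.

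\begin{remark}
We assume that $I$ bounds $n$, the number of gates or terms, and the norms $\norm{h_v}$, and that all matrix entries can be computed to $b$ bits in time polynomial in $I$ and $b$. Each measurement basis is given by a unitary over $\mathbb Q(i)$, computed from the earlier outcomes in time $I^{O(1)}$. In Theorem~\ref{thm:gibbs}, the running time may also contain a factor depending on $q$ alone. We have not optimized any constants. The hypotheses do not involve $\Delta$ except through the sums at each site, but the exponent in \eqref{eq:time} does. For unbounded $\Delta$ we obtain only quasi-polynomial time.
\end{remark}

\subsection{Proof overview}

Each state above is a sum, over partitions of $V$ into connected sets $\gamma$, of tensor products of vectors $w_\gamma\in\cH_\gamma$. The vectors on single sites have norm one and the others are small. Restricting the partitions to a subset $U$ defines a smaller state $\Psi_U$, with outcome distribution $\mu_U$.

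\subsubsection{\bf The flow of Jain, Mizgerd, and Pham}
A similar gap between counting and sampling arose for the Lov\'asz Local Lemma. Liu, Wang, Yin, Zhang, and Zhou \cite{LWYZZ} counted solutions using a signed expansion, and that expansion also fails to survive conditioning. Jain, Mizgerd, and Pham \cite{JMP} turned it into a sampler. (Other samplers were found concurrently in \cite{Ach} and in a revision of \cite{LWYZZ}.) Following Wang and Yin \cite{WY}, they insert one constraint at a time. They write the resulting change in distribution as a signed sum of local terms, each multiplied by the distribution of an instance with some constraints \emph{deleted}. A local term of total mass zero is a flow along resampling moves. The leftover mass is carried back through a corridor of smaller insertions.

We use this construction with sites in place of constraints. It gives
\[
\mu_U-\mu_{\{v\}}\otimes\mu_{U\setminus v}\approx\frac1{\norm{\Psi_U}^2}\sum_{A\ni v}\xi_A\otimes|\Psi_{U\setminus A}|^2,
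\]
where $A$ ranges over connected sets of size $O(\log(2n/\delta))$ and each $\xi_A$ is a computable signed measure of mass zero. Our chain follows this flow until it is absorbed, as in the classical decomposition of a flow into paths. So we need only the $\ell^1$ norm of the flow, whereas \cite{JMP} runs a reversible chain and bounds the energy.

\subsubsection{\bf Ratios of amplitudes}
In \cite{JMP} the weight of a configuration is explicit. Here a step from $x$ requires the relative sizes of the amplitudes $z_A=\Psi_{U\setminus A}(x)$. These are sums of exponentially many complex terms. A typical $x$ may contain linearly many unlikely outcomes, and the denominators in the usual recursion for the ratios may vanish.

Our main new step computes the ratios without that recursion. The numbers $z_T$ satisfy a homogeneous linear system. If $y$ is any other solution, the determinant $z_Ty_{T'}-z_{T'}y_T$ satisfies a recursion of its own, with no denominators, and it vanishes when $T=T'$. Only very unlikely branches of this recursion avoid $T=T'$ for long. Hence any two solutions of moderate growth are nearly proportional. The true solution has moderate growth on average over $x$, because its mean square is the squared norm of a smaller state. We can therefore truncate the system and compute a solution of least norm.

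Showing that every feasible point of a truncated system is accurate is in the spirit of Moitra's linear programming method \cite{Moi}. The linear equations are those of Gruber and Kunz \cite{GK}.

\section{Preliminaries}\label{sec:prelim}

Put $R=8q$ and $\kappa=2R$. A \emph{polymer} is a nonempty connected subset of $V$. There are at most $(e\Delta)^j$ polymers of size $j$ containing a given site, and they can be listed in time $n^{O(1)}\Delta^{O(j)}$.

A \emph{polymer state} is specified by vectors $w_\gamma\in\cH_\gamma$, one for each polymer, such that
\begin{equation}\label{eq:small}
\norm{w_{\{v\}}}=1,\qquad
\sum_{\gamma\ni v,\ |\gamma|\ge2}\kappa^{|\gamma|}\norm{w_\gamma}\le1\qquad(v\in V).
\end{equation}
For $U\subseteq V$, let $\Psi_U=\sum_{\cP}\bigotimes_{\gamma\in\cP}w_\gamma$, where $\cP$ runs over the partitions of $U$ into polymers. In particular $\Psi_\emptyset=1$. Separating the block that contains $u\in U$ gives
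\begin{equation}\label{eq:recursion}
\Psi_U=\sum_{\gamma:\,u\in\gamma\subseteq U}w_\gamma\otimes\Psi_{U\setminus\gamma}.
\end{equation}
We regard vectors in $\cH_U$ as functions on $[q]^U$, and evaluate them on longer strings by restriction. Write
\[
Z_U(x)=|\Psi_U(x)|^2,\qquad N_U=\norm{\Psi_U}^2,\qquad \mu_U=Z_U/N_U,\qquad \pi_U=\bigotimes_{v\in U}\mu_{\{v\}}.
\]
All of our results follow from the next theorem, as we show in Section~\ref{sec:applications}.

\begin{theorem}\label{thm:polymer}
Suppose that \eqref{eq:small} holds and that $w_\gamma$ can be computed to $b$ bits in time $(Ib)^{O(1)}q^{O(|\gamma|)}$. Then every adaptive product measurement of $\Psi_V/\norm{\Psi_V}$ can be sampled to within $\delta$ in time \eqref{eq:time}.
\end{theorem}

\begin{lemma}\label{lem:deletion}
If $T\subseteq U\subseteq V$, then $N_{U\setminus T}\le4^{|T|}N_U$. In particular, $N_U>0$.
\end{lemma}

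\begin{proof}
We show by induction on $|U|$ that $\norm{\Psi_{U\setminus v}}\le2\norm{\Psi_U}$ for $v\in U$. For $\gamma\ni v$, the induction hypothesis gives $\norm{\Psi_{U\setminus\gamma}}\le2^{|\gamma|-1}\norm{\Psi_{U\setminus v}}$. By \eqref{eq:recursion} and \eqref{eq:small},
\[
\norm{\Psi_U}\ge\norm{\Psi_{U\setminus v}}\Bigl(1-\sum_{\gamma\ni v,\ |\gamma|\ge2}2^{|\gamma|-1}\norm{w_\gamma}\Bigr)\ge\frac12\norm{\Psi_{U\setminus v}}.\qedhere
\]
\end{proof}

Fix $\delta$, and let $L=\lceil\log_4(1000n/\delta)\rceil$. We first simplify the weights. Put $w'_\gamma=0$ if $|\gamma|>L$. Otherwise, let $w'_\gamma$ be an approximation to $w_\gamma$ over $\mathbb Q(i)$, of norm one if $|\gamma|=1$ and of norm at most $\norm{w_\gamma}$ if $|\gamma|\ge2$. By \eqref{eq:small}, we can arrange that
\[
\sum_\gamma2^{|\gamma|}\norm{w_\gamma-w_\gamma'}\le2n4^{-L}.
\]
Replace the weights one at a time. Condition \eqref{eq:small} holds throughout. Each replacement adds $(w'_\gamma-w_\gamma)\otimes\Psi_{V\setminus\gamma}$ to $\Psi_V$, and by Lemma~\ref{lem:deletion} this has norm at most $2^{|\gamma|}\norm{w_\gamma-w'_\gamma}\norm{\Psi_V}$. The total relative change is at most $\exp(2n4^{-L})-1\le\delta/250$. So the outcome law of any measurement changes by at most $\delta/125$.

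Until Section~\ref{sec:applications}, we work with the new weights and call them $w_\gamma$. They are rational, and they vanish for $|\gamma|>L$. We call a computation \emph{efficient} if it takes time \eqref{eq:time}.

\begin{proposition}\label{prop:insert}
For $v\in U\subseteq V$, there is an efficient randomized map $\mathsf{Insert}(U,v,\cdot)$ from $[q]^{U\setminus v}$ to $[q]^U$ that sends $\mu_{U\setminus v}$ to a law within total variation distance $\delta/(8n)$ of $\mu_U$.
\end{proposition}

We define this map in Section~\ref{sec:chain} and prove the proposition in Section~\ref{sec:analysis}.

\subsection{The exploration of a pair}

Put $b_\gamma=1$ for singletons. For other polymers, fix a rational $b_\gamma$ with $\norm{w_\gamma}\le b_\gamma\le2\norm{w_\gamma}$.

Let $T\ne T'$ be subsets of $U$, and let $u$ be the least site of $T\mathbin\triangle T'$. Exactly one of the two sets misses $u$. A \emph{step} from $(T,T')$ adds to that set a polymer $\gamma\subseteq U$ that contains $u$, has size at most $L$, and is disjoint from that set. The step has weight $b_\gamma$, and the weight of a sequence of steps is the product of their weights. Every step increases $|T|+|T'|$. If $T\cup T'$ is connected, it stays connected. Define
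\[
\varphi(T,T')=R^{|T\cup T'|}\,2^{|T\triangle T'|}.
\]

\begin{lemma}\label{lem:explore}
Fix a starting pair $(A,B)$ and a set of terminal pairs that includes all pairs $(T,T)$. Let $P_{A,B}(T,T')$ be the total weight of the sequences of steps from $(A,B)$ that first become terminal at $(T,T')$. Then
\[
\sum_{T,T'}P_{A,B}(T,T')\,\varphi(T,T')\le\varphi(A,B).
\]
\end{lemma}

\begin{proof}
Adding the singleton $\{u\}$ preserves the union and removes $u$ from the symmetric difference, so it halves $\varphi$. Adding a larger polymer $\gamma$ enlarges the union by at most $|\gamma|-1$ and the symmetric difference by at most $|\gamma|-2$. It therefore multiplies $\varphi$ by at most $\kappa^{|\gamma|}/(4R)$. By \eqref{eq:small}, the weighted sum of these factors over all steps is at most $\frac12+\frac2{4R}\le1$. The lemma follows by downward induction on $|A|+|B|$.
\end{proof}

\subsection{The expansion of the outcome distribution}

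Call two partitions of a set $T$ \emph{linked} if no nonempty proper subset of $T$ is a union of blocks of each of them. Define
\[
W_T(x)=\sum_{\cP,\cP'}\prod_{\gamma\in\cP}w_\gamma(x)\prod_{\gamma\in\cP'}\overline{w_\gamma(x)},
\]
where the sum is over linked pairs of partitions of $T$ into polymers. Exchanging $\cP$ and $\cP'$ shows that $W_T$ is real. It vanishes unless $T$ is connected, and $W_{\{u\}}=\pi_{\{u\}}$.

\begin{lemma}\label{lem:expansion}
For $u\in U$,
\begin{equation}\label{eq:expansion}
Z_U=\sum_{T:\,u\in T\subseteq U}W_T\otimes Z_{U\setminus T},
\qquad\text{and}\qquad
\sum_{T\ni u,\ |T|\ge2}R^{|T|}\norm{W_T}_1\le2.
\end{equation}
\end{lemma}

\begin{proof}
Expand $\Psi_U\overline{\Psi_U}$ over pairs of partitions. Grouping the pairs by the smallest set $T\ni u$ that is a union of blocks of both gives the identity.

For the bound, Cauchy--Schwarz shows that a linked pair contributes at most the product of the norms of its blocks to $\norm{W_T}_1$. Let $\gamma\in\cP$ and $\gamma'\in\cP'$ be the blocks containing $u$. Since $|T|\ge2$, they are not both singletons. Start an exploration in $V$ from $(\gamma,\emptyset)$ if $|\gamma|\ge2$, and from $(\{u\},\gamma')$ otherwise. Always add blocks of $\cP$ to the first set and blocks of $\cP'$ to the second. Because the partitions are linked, the two sets first agree when both equal $T$. The start and the steps determine $(\cP,\cP')$. Lemma~\ref{lem:explore}, with only the equal pairs terminal, now bounds the sum by
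\[
\sum_{\gamma\ni u,\ |\gamma|\ge2}\norm{w_\gamma}\bigl(\varphi(\gamma,\emptyset)+\varphi(\{u\},\gamma)\bigr)
\le2\sum_{\gamma\ni u,\ |\gamma|\ge2}\kappa^{|\gamma|}\norm{w_\gamma}\le2.\qedhere
\]
\end{proof}

Applying \eqref{eq:recursion} and \eqref{eq:expansion} to the subsets of $T$ computes $W_T$ exactly. This is efficient for $|T|\le L$.

\section{Estimating ratios of amplitudes}\label{sec:ratios}

Fix $v\in U$. Let $\cA$ consist of the empty set and the polymers $A\subseteq U$ with $v\in A$ and $|A|\le L$. Thus $|\cA|\le(e\Delta)^{L+1}$. For $x\in[q]^U$ and $T\subseteq U$, write $z_T(x)=\Psi_{U\setminus T}(x)$. By Lemma~\ref{lem:deletion},
\begin{equation}\label{eq:mean-square}
\sum_{x\in[q]^U}|z_T(x)|^2=q^{|T|}N_{U\setminus T}\le(4q)^{|T|}N_U.
\end{equation}

A \emph{query} is a list of at most $q|\cA|$ pairs $(a_i,f_i)$. The $a_i$ are nonnegative rationals with $\sum_ia_i\le2q$. Each $f_i(y)=\sum_{A\in\cA}f_{iA}y_A$ is a linear form over $\mathbb Q(i)$ with $\sum_A|f_{iA}|\le2$. Given a query, put
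\[
M(y)=\sum_ia_i|f_i(y)|^2,\qquad p_i(y)=\frac{a_i|f_i(y)|^2}{M(y)}.
\]
Our goal is to approximate the probability vector $p(z(x))$.

\begin{proposition}\label{prop:ratios}
There are numbers $\lambda_T\ge0$, depending only on $G,U,v,q,L$ and the $b_\gamma$, such that
\[
\sum_{T\subseteq U}(4q)^{|T|}\lambda_T\le4^{-L}
\]
and the following holds. Given $x$ and a query, an efficient deterministic algorithm returns a probability vector $\widehat p$. If $z=z(x)$ has $M(z)>0$, then
\[
M(z)\,\norm{\widehat p-p(z)}_{\TV}\le\sum_{T\subseteq U}\lambda_T|z_T|^2.
\]
\end{proposition}

\subsection{The estimator}

Let $L'$ be the least integer greater than $2L$ such that
\begin{equation}\label{eq:Lprime}
16\,q^{3/2}|\cA|^{5/2}\kappa^{2L}\,2^{-L'}\le4^{-L}.
\end{equation}
Then $L'=O(L\log(q\Delta))$. Declare $(T,T')$ terminal if $T=T'$ or $|T\cup T'|\ge L'$, and explore from every pair in $\cA^2$. For $T\ne T'$, put $P(T,T')=\sum_{A,B\in\cA}P_{A,B}(T,T')$, and put $P(T,T)=0$.

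Introduce a complex variable $y_T$ for each set $T$ that occurs in a reachable pair. For each reachable nonterminal pair, let $u$ be the site examined there and let $S$ be the set that misses it. Impose the equation
\begin{equation}\label{eq:system}
y_S=\sum_{\gamma:\,u\in\gamma\subseteq U\setminus S,\ |\gamma|\le L}w_\gamma(x)\,y_{S\cup\gamma}.
\end{equation}
By \eqref{eq:recursion}, $z(x)$ is a solution of this system. Define the positive semidefinite form
\[
Q(y)=\sum_{T,T'}P(T,T')\bigl(|y_T|^2+|y_{T'}|^2\bigr).
\]
The algorithm is as follows.
\begin{enumerate}
\item For each $i$ with $a_i>0$, minimize $Q(y)$ subject to \eqref{eq:system} and $f_i(y)=1$, if these equations are consistent.
\item Among the minimizers found, keep one for which $Q(y)/a_i$ is least, and return $\widehat p=p(y)$. If none was found, put all the mass on the first index.
\end{enumerate}

In every reachable pair, $T\cup T'$ is empty or is a polymer containing $v$ of size less than $L'+L$. So there are $\Delta^{O(L')}$ such pairs. We compute $P$ by dynamic programming in order of $|T|+|T'|$. Each minimization is a least-squares problem over $\mathbb Q(i)$, which we solve exactly by Gaussian elimination. The algorithm is therefore efficient.

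\subsection{Accuracy}

\begin{lemma}\label{lem:determinant}
If $y$ and $z$ both solve \eqref{eq:system}, then
\[
|z_Ay_B-z_By_A|\le\sqrt{Q(z)Q(y)}\qquad(A,B\in\cA).
\]
\end{lemma}

\begin{proof}
Let $D(T,T')=z_Ty_{T'}-z_{T'}y_T$. Consider a reachable nonterminal pair, and suppose that $T'$ is the set missing $u$; the other case is symmetric. Applying \eqref{eq:system} to both $y_{T'}$ and $z_{T'}$ gives
\[
D(T,T')=\sum_\gamma w_\gamma(x)\,D(T,T'\cup\gamma).
\]
The sum is over the steps from $(T,T')$, and $|w_\gamma(x)|\le b_\gamma$. Iterate until every pair is terminal. Since $D(T,T)=0$,
\[
|D(A,B)|\le\sum_{T,T'}P(T,T')\bigl(|z_T||y_{T'}|+|z_{T'}||y_T|\bigr).
\]
By Cauchy--Schwarz, the right side is at most $\sqrt{Q(z)Q(y)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ratios}]
Suppose that $M(z)>0$. Some index $i$ has $a_i|f_i(z)|^2\ge M(z)/(q|\cA|)$, and $z/f_i(z)$ is feasible for that index. The vector $y$ kept by the algorithm, with its index $j$, has $M(y)\ge a_j$. Hence
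\begin{equation}\label{eq:least}
\frac{Q(y)}{M(y)}\le\frac{Q(y)}{a_j}\le\frac{Q(z)}{a_i|f_i(z)|^2}\le q|\cA|\,\frac{Q(z)}{M(z)}.
\end{equation}

Let $\zeta$ and $\eta$ be the unit vectors with entries $\sqrt{a_i/M(z)}\,f_i(z)$ and $\sqrt{a_i/M(y)}\,f_i(y)$. Total variation distance is at most the trace distance between pure states. With Lagrange's identity, this gives
\[
\norm{p(y)-p(z)}_{\TV}^2\le1-|\langle\zeta,\eta\rangle|^2=\frac12\sum_{i,j}|\zeta_i\eta_j-\zeta_j\eta_i|^2.
\]
By bilinearity and Lemma~\ref{lem:determinant}, $|f_i(z)f_j(y)-f_j(z)f_i(y)|\le4\sqrt{Q(z)Q(y)}$. Using $\sum_ia_i\le2q$ and \eqref{eq:least}, we obtain
\[
\norm{p(y)-p(z)}_{\TV}\le8q\sqrt{\frac{Q(z)Q(y)}{M(z)M(y)}}\le8q^{3/2}|\cA|^{1/2}\,\frac{Q(z)}{M(z)}.
\]
So we may take $\lambda_T=8q^{3/2}|\cA|^{1/2}\sum_{T'}(P(T,T')+P(T',T))$.

It remains to bound these numbers. If $P(T,T')>0$, then $|T\cup T'|\ge L'$, and so $(4q)^{|T\cup T'|}\le2^{-L'}\varphi(T,T')$. Also $\varphi(A,B)\le\kappa^{2L}$ for $A,B\in\cA$. By Lemma~\ref{lem:explore} and \eqref{eq:Lprime},
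\[
\sum_T(4q)^{|T|}\lambda_T\le16q^{3/2}|\cA|^{1/2}\,2^{-L'}|\cA|^2\kappa^{2L}\le4^{-L}.\qedhere
\]
\end{proof}

\section{The insertion chain}\label{sec:chain}

We keep $v$, $U$ and $\cA$ as above, and write $\mu^-=\pi_{\{v\}}\otimes\mu_{U\setminus v}$. For a family $\omega=(\omega_A)$ of signed measures, with $\omega_A$ defined on $[q]^A$, let
\[
\norm\omega_R=\sum_AR^{|A|}\norm{\omega_A}_1,\qquad
[\omega]=\sum_A\omega_A\otimes Z_{U\setminus A}.
\]

\subsection{The flow}

The next proposition is the counterpart of the recursion for conditional distributions in \cite[Section~2]{JMP}.

\begin{proposition}\label{prop:flow}
We can efficiently compute rational signed measures $\xi_A$, for $\emptyset\ne A\in\cA$, each of total mass zero, such that $\norm\xi_R\le6$ and
\[
\bigl\lVert\mu_U-\mu^--[\xi]/N_U\bigr\rVert_1\le10\cdot4^{-L}.
\]
\end{proposition}

\begin{proof}
Let $A\ni v$ be a polymer in $U$. Order it as $u_1=v,u_2,\dots,u_{|A|}$ so that each prefix $A_j=\{u_1,\dots,u_j\}$ is connected. Apply \eqref{eq:expansion} to $Z_{U\setminus A_j}$ at the site $u_{j+1}$, multiply by $\pi_{A_j}$, and sum over $j$. The singleton terms telescope, leaving
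\begin{equation}\label{eq:corridor}
\pi_A\otimes Z_{U\setminus A}
=\pi_{\{v\}}\otimes Z_{U\setminus v}
-\sum_{j=1}^{|A|-1}\sum_T(\pi_{A_j}\otimes W_T)\otimes Z_{U\setminus(A_j\cup T)}.
\end{equation}
Here $T$ runs over the polymers of size at least two with $u_{j+1}\in T\subseteq U\setminus A_j$. Each $A_j\cup T$ is a polymer containing $v$. By Lemma~\ref{lem:expansion}, the measures $\pi_{A_j}\otimes W_T$ form a family of norm at most
\begin{equation}\label{eq:contraction}
2\sum_{j<|A|}R^j\le\frac2{R-1}R^{|A|}\le\frac17R^{|A|}.
\end{equation}

Let $\omega^{0}$ be the family of the $W_A$ with $v\in A\subseteq U$ and $|A|\ge2$. Then
\[
Z_U=\pi_{\{v\}}\otimes Z_{U\setminus v}+[\omega^0],\qquad\norm{\omega^0}_R\le2.
\]
For $r=0,\dots,L-1$, we process $\omega^r$ as follows. Discard the terms with $|A|>L$. For each other $A$, let $\theta_A$ be the total mass of $\omega_A^r$, and split
\[
\omega_A^r=(\omega_A^r-\theta_A\pi_A)+\theta_A\pi_A.
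\]
Add the first part to $\xi_A$, which is initially zero. Rewrite the contribution of the second part using \eqref{eq:corridor}. This produces a multiple of $\pi_{\{v\}}\otimes Z_{U\setminus v}$ together with new terms, which form $\omega^{r+1}$. Discarded terms are never computed, so the procedure is efficient.

By \eqref{eq:contraction}, $\norm{\omega^r}_R\le2\cdot7^{-r}$. These norms sum to at most $3$, and hence $\norm\xi_R\le6$. At the end we have
\[
Z_U=c\,\pi_{\{v\}}\otimes Z_{U\setminus v}+[\xi]+\rho
\]
for some real $c$, where $\rho$ consists of the discarded terms and $[\omega^L]$. Lemma~\ref{lem:deletion} gives
\[
\norm{\omega_A\otimes Z_{U\setminus A}}_1\le4^{|A|}\norm{\omega_A}_1N_U\le4^{-|A|}R^{|A|}\norm{\omega_A}_1N_U.
\]
Therefore $\norm\rho_1\le(3\cdot4^{-L}+2\cdot7^{-L})N_U\le5\cdot4^{-L}N_U$. Finally, $[\xi]$ has total mass zero. Comparing total masses gives $|cN_{U\setminus v}-N_U|\le\norm\rho_1$, and the proposition follows on dividing by $N_U$.
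\end{proof}

\subsection{Transitions}

Write $\xi_A=\xi_A^+-\xi_A^-$ for the decomposition into positive and negative parts. The two parts have equal mass. At a string $x$, we use the query indexed by $\cA$ with
\[
f_A(y)=y_A,\qquad a_\emptyset=1,\qquad a_A=\xi_A^-(x_A)\quad(A\ne\emptyset).
\]
The empty set is listed first. This is a valid query, since $\sum_Aa_A\le1+6/R\le2$.

The map $\mathsf{Insert}(U,v,\cdot)$ extends its input to $x\in[q]^U$ by drawing $x_v\sim\pi_{\{v\}}$. It then repeats the following at most $t_{\max}=\lceil20n/\delta\rceil$ times.
\begin{enumerate}
\item Compute $\widehat p$ at $x$ by Proposition~\ref{prop:ratios}, and draw $A\sim\widehat p$.
\item If $A=\emptyset$, stop and return $x$.
\item Otherwise, redraw $x_A$ from $\xi_A^+/\norm{\xi_A^+}_1$.
\end{enumerate}
If it has not stopped by then, it returns the current string. The algorithm of Section~\ref{sec:ratios} gives positive probability only to indices with $a_A>0$, so the last rule is well defined.

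\section{Analysis of the insertion chain}\label{sec:analysis}

\begin{proof}[Proof of Proposition~\ref{prop:insert}]
Efficiency is clear from the construction. Suppose that the input has law $\mu_{U\setminus v}$, so that the initial string has law $\mu^-$. Define a nonnegative measure on $[q]^U$ by
\[
\sigma=\mu_U+[\xi^-]/N_U.
\]
For the query at $x$, we have $\sigma(x)=M(z(x))/N_U$. By Lemma~\ref{lem:deletion} and $\norm\xi_R\le6$, the total mass of $\sigma$ is at most $2$.

Let $\widehat s(x)$ be the probability of stopping at $x$, and let $\widehat K$ be the substochastic matrix of the moves. Let $s$ and $K$ be the same objects for the ideal chain, which uses $p(z(x))$ in place of $\widehat p$; they are needed only where $\sigma>0$. In the ideal chain, the mass of $\sigma$ that selects $A\ne\emptyset$ is $\xi_A^-\otimes Z_{U\setminus A}/N_U$. Redrawing $x_A$ turns it into $\xi_A^+\otimes Z_{U\setminus A}/N_U$. Thus
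\[
\sigma(x)s(x)=\mu_U(x),\qquad \sigma K=[\xi^+]/N_U,
\]
and Proposition~\ref{prop:flow} says that $\norm{\sigma-\mu^--\sigma K}_1\le10\cdot4^{-L}$.

Proposition~\ref{prop:ratios} and \eqref{eq:mean-square} give
\[
\sum_x\sigma(x)\norm{\widehat p-p(z(x))}_{\TV}\le\sum_T(4q)^{|T|}\lambda_T\le4^{-L}.
\]
It follows that $\sum_x|\sigma(x)\widehat s(x)-\mu_U(x)|\le4^{-L}$ and that
\[
\sigma=\mu^-+\sigma\widehat K+\epsilon,\qquad\norm\epsilon_1\le12\cdot4^{-L}.
\]
Iterating the last identity and dropping the nonnegative term $\sigma\widehat K^{t_{\max}}$ yields the pointwise bound
\begin{equation}\label{eq:visits}
\sum_{t<t_{\max}}\mu^-\widehat K^t\le\sigma+\sum_{t<t_{\max}}|\epsilon|\widehat K^t.
\end{equation}

We use \eqref{eq:visits} twice. First, take total masses. The mass of $\mu^-\widehat K^t$ is nonincreasing in $t$, so the chain fails to stop with probability at most $2/t_{\max}+\norm\epsilon_1$.

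Second, multiply by $\widehat s$. The left side becomes the law of the output restricted to the event that the chain stops. The last sum becomes a measure of mass at most $\norm\epsilon_1$, because a chain started from $|\epsilon|$ stops at most once. Hence the output law is at most $\mu_U$ plus a nonnegative measure of mass
\[
4^{-L}+2\norm\epsilon_1+\frac2{t_{\max}}\le25\cdot4^{-L}+\frac\delta{10n}\le\frac\delta{8n}.
\]
This bounds the total variation distance.
\end{proof}

\section{The sampling algorithm}\label{sec:sampling}

The algorithm has two phases. The first inserts the sites $1,\dots,n$ in order, starting from the empty string. Randomized maps do not increase total variation distance. By Proposition~\ref{prop:insert}, the result is within $\delta/8$ of $\mu_V$.

The second phase changes the measurement bases one site at a time, as in the gate-by-gate method of Bravyi, Gosset, and Liu \cite{BGL22}. Let $\mu^{(i)}$ be the outcome law when sites $1,\dots,i$ are measured as prescribed and the other sites are measured in the standard basis. Thus $\mu^{(0)}=\mu_V$, and $\mu^{(n)}$ is the target. Given the earlier outcomes, the basis used at site $i$ does not affect the joint law of the other sites. So $\mu^{(i-1)}$ and $\mu^{(i)}$ have the same marginal on $V\setminus i$. It suffices to redraw $x_i$ from its conditional law under $\mu^{(i)}$.

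\begin{proof}[Proof of Theorem~\ref{thm:polymer}]
Fix $i$. For a string $x$, let $w^x_\gamma$ be $w_\gamma$ written in the bases that $x_1,\dots,x_{i-1}$ prescribe at the sites $1,\dots,i$. These weights are rational and have the same norms as before. Hence Proposition~\ref{prop:ratios} applies to them with $U=V$ and $v=i$, and with coefficients $\lambda_T$ that do not depend on $x$.

Let $z_T(x)$ be the corresponding amplitudes. For fixed $x_T$, the product vectors on $V\setminus T$ indexed by $x_{V\setminus T}$ form an orthonormal basis. Indeed, two strings that first differ at site $j$ use the same basis at $j$. So \eqref{eq:mean-square} still holds.

To redraw $x_i$, reset it to $1$ and use the query indexed by $c\in[q]$ with
\[
a_c=1,\qquad f_c(y)=\sum_{\gamma\ni i,\ |\gamma|\le L}w^x_\gamma(x_{V\setminus i},c)\,y_\gamma.
\]
It is valid by \eqref{eq:small}. By \eqref{eq:recursion}, $M(z)/N_V$ is the marginal probability of $x_{V\setminus i}$ under $\mu^{(i)}$, and $p(z)$ is the required conditional law. Proposition~\ref{prop:ratios} and \eqref{eq:mean-square} show that drawing from $\widehat p$ adds at most $4^{-L}$ to the total variation error.

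The simplification of the weights and the two phases contribute a total error of at most $\delta/125+\delta/8+n4^{-L}<\delta/2$. Making the random choices with finitely many fair bits costs at most another $\delta/2$. There are $O(n^2/\delta)$ efficient steps, so the running time is \eqref{eq:time}.
\end{proof}

\section{Circuits and Gibbs states}\label{sec:applications}

\subsection{Circuits}

The following expansion is standard; compare \cite{MM}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $A_g=\Id+E_g$ for each multi-site gate and expand the product. Each term is indexed by the set of gates for which $E_g$ was chosen. It factorizes over the connected components of this set, where two gates are adjacent if their supports meet.

Let $w_{\{v\}}$ be $\phi_v$ after the single-site gates at $v$. For $|\gamma|\ge2$, let $w_\gamma$ be the sum of the factors belonging to connected sets $F$ of gates whose supports have union $\gamma$. Then $\Psi=\Psi_V$ and
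\[
\norm{w_\gamma}\le\sum_F\prod_{g\in F}\norm{E_g}.
\]

Put $\alpha_g=\kappa^{|X_g|}\norm{E_g}$, so that \eqref{eq:main} reads $\sum_{g:\,v\in X_g}2^{|X_g|}\alpha_g\le1$. Let $Y_v$ be the sum of $\prod_{g\in F}\alpha_g$ over the empty set and all connected sets $F$ that cover $v$. We claim that $Y_v\le2$, by induction on the number of available gates. If no gate acts on $v$, then $Y_v=1$. Otherwise, remove from $F$ the gates acting on $v$. Each remaining component covers some other site of a removed gate, and different components cover disjoint sets of sites. The induction hypothesis gives
\[
Y_v\le\prod_{g:\,v\in X_g}\bigl(1+2^{|X_g|-1}\alpha_g\bigr)\le e^{1/2}\le2.
\]
Since $|\gamma|\le\sum_{g\in F}|X_g|$, the sum in \eqref{eq:small} is at most $Y_v-1\le1$. So $\Psi$ is a polymer state, and it is nonzero by Lemma~\ref{lem:deletion}.

For every $U$, the vector $\Psi_U$ is the output of the circuit consisting of the gates inside $U$. We compute it by direct simulation for all $U\subseteq\gamma$, and then recover $w_\gamma$ from \eqref{eq:recursion}. This takes time $(Ib)^{O(1)}q^{O(|\gamma|)}$ for $b$ bits of precision, so Theorem~\ref{thm:polymer} applies.
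\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dynamics}]
The Trotter formula with $r=I^{O(1)}/\delta$ rounds approximates $e^{-itH}$ to within $\delta/2$. Each two-site gate has $\norm{e^{-ith_e/r}-\Id}\le|t|/r$, and at most $r\Delta$ of them act on a given site. So \eqref{eq:main} holds, and we apply Theorem~\ref{thm:main} with accuracy $\delta/2$.
\end{proof}

\subsection{Gibbs states}

We write a purification of the Gibbs state as the output of a non-unitary circuit satisfying \eqref{eq:main}. We use the ansatz of Kirkwood and Thomas \cite{KT}, with the commutator estimates of \cite{Yar,BDL}, and follow it along imaginary time.

Choose the basis at each site so that $h_v\ket0=0$ and $h_v\ge\Id-\ket0\bra0$, shifting $h_v$ by a scalar if necessary. Give each site a second copy of $\mathbb C^q$, and let
\[
\widetilde H=H\otimes\Id+\Id\otimes H^{\mathsf T}=H_0+\sum_X\widetilde V_X,
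\qquad
\Phi=\bigotimes_v\sum_{a=0}^{q-1}\ket{aa},
\]
where $H_0$ collects the single-site terms. Then $e^{-\tau\widetilde H}\Phi$ is an unnormalized purification of the Gibbs state at $\beta=4\tau$. The doubled sites have dimension $q^2$, and $\norm{\widetilde V_X}\le2\norm{V_X}$. Each single-site term of $H_0$ has ground state $\ket{00}$, ground energy $0$, and gap at least $1$. Let $\Omega$ be the product of these ground states.

For $S\ne\emptyset$, say that $f\in(\mathbb C^{q^2})^{\otimes S}$ is \emph{excited on $S$} if each tensor factor is orthogonal to $\ket{00}$, or if $f$ is a sum of such products. We identify $f$ with the operator $\ket f\bra{00}^{\otimes S}$, which has the same norm. These operators commute, and a product of two of them vanishes when their sets meet. Let $\mathfrak A$ be the nilpotent algebra that they span. For $C=\sum_SC_S\in\mathfrak A$, put $\norm C_1=\sum_S\norm{C_S}$. A vector whose $\Omega$-coefficient is one can be written uniquely as $e^C\Omega$ with $C\in\mathfrak A$. In particular, $\Phi=e^{C(0)}\Omega$, where $C(0)$ has one term of norm at most $\sqrt q$ at each site.

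For $C\in\mathfrak A$, the commutator $[H_0,C]$ lies in $\mathfrak A$, so $e^{-C}H_0e^C\Omega=H_0C\Omega$. Hence $e^{C(\tau)}\Omega$ is proportional to $e^{-\tau\widetilde H}\Phi$ provided that
\begin{equation}\label{eq:ode}
C'\Omega=-H_0C\Omega-\Pi\sum_Xe^{-C}\widetilde V_Xe^{C}\Omega,
\end{equation}
where $\Pi$ is the projection orthogonal to $\Omega$.

Put $K=32q^2$ and $B=K\sqrt q+1$. We choose $\Lambda(q)$ large enough that
\begin{equation}\label{eq:eps}
\varepsilon:=\max_u\sum_{X\ni u}(1+|X|)\bigl(2Ke^{2B}\bigr)^{|X|}\norm{\widetilde V_X}\le\frac1{4(1+2B)}.
\end{equation}

\begin{lemma}\label{lem:imaginary}
Equation \eqref{eq:ode} has a solution for all $\tau\ge0$ of the form
\[
C(\tau)=C^0(\tau)+\sum_{|\gamma|\ge2}c_\gamma(\tau).
\]
Here $C^0(\tau)\Omega=e^{-\tau H_0}C(0)\Omega$. For each polymer $\gamma$, the operator $c_\gamma\in\mathfrak A$ acts on $\gamma$ and depends only on the terms of $H$ inside $\gamma$. Moreover,
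\[
\sum_{\gamma\ni v}K^{|\gamma|}\norm{c_\gamma(\tau)}\le\frac14\quad(v\in V),
\qquad
\norm{C'(\tau)}_1\le e^{-\tau/2}\norm{C'(0)}_1.
\]
\end{lemma}

\begin{proof}
Expand $e^{-C}\widetilde V_Xe^C=\sum_j\frac1{j!}[\cdots[\widetilde V_X,C],\dots,C]$. Consider a nested commutator with operators $f_1,\dots,f_j$ excited on $S_1,\dots,S_j$. It is symmetric in the $f_i$, so it vanishes unless every $S_i$ meets $X$. Its norm is at most $2^j\norm{\widetilde V_X}\prod_i\norm{f_i}$. Applied to $\Omega$, it has components only on sets $S$ that agree with $\bigcup_iS_i$ outside $X$. There are at most $2^{|X|}$ such sets, and each nonempty one satisfies
\begin{equation}\label{eq:sizes}
|S_i|\le|S|+|X|\le(1+|X|)|S|.
\end{equation}

Write \eqref{eq:ode} in Duhamel form and solve it order by order in the perturbation. On vectors excited on $S$, the operator $e^{-tH_0}$ has norm at most $e^{-t|S|}$. So the time integral multiplies the supremum of the norm by at most $1/|S|$. Give each term a label $\gamma$ that contains its set $S$. A term of order zero is labeled by its site. A term obtained from $X$ and from terms labeled $\gamma_1,\dots,\gamma_j$ is labeled by the polymer $X\cup\gamma_1\cup\dots\cup\gamma_j$. Let the \emph{size} of a term be $K^{|\gamma|}$ times the supremum over $\tau$ of its norm.

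We show by induction on $r$ that, for each $v$, the terms of orders $1,\dots,r$ with $v\in\gamma$ have total size at most $1/4$. By the induction hypothesis, the terms of order less than $r$ with a given site in their label have total size at most $B$. So those whose set meets $X$ have total size at most $|X|B$. The new terms with $v\in X$ therefore have total size at most
\[
\sum_{X\ni v}(2K)^{|X|}e^{2|X|B}\norm{\widetilde V_X}\le\varepsilon.
\]
In any other new term, $v$ lies in some $\gamma_i$. There are $j$ choices of $i$, and by symmetry we may take $i=1$. Fix this first term, and use \eqref{eq:sizes} to bound $1/|S|$ by $(1+|X|)/|S_1|$. Summing over $X$, $j$, and the other terms multiplies its size by at most
\[
\frac1{|S_1|}\sum_{X\cap S_1\ne\emptyset}(1+|X|)(2K)^{|X|}\,2e^{2|X|B}\norm{\widetilde V_X}\le2\varepsilon.
\]
The total is at most $(1+2B)\varepsilon\le1/4$, which completes the induction. The series converges uniformly in $\tau$ and solves \eqref{eq:ode}. We let $c_\gamma$ be the sum of the terms of positive order labeled $\gamma$.

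For the last assertion, differentiate \eqref{eq:ode}. The operator $D=C'$ satisfies
\[
D'\Omega=-H_0D\Omega-\Pi\sum_X\bigl[e^{-C}\widetilde V_Xe^C,D\bigr]\Omega.
\]
By the same commutator bounds, the component $D_S$ contributes at most $2\varepsilon|S|\norm{D_S}$ to the $\norm\cdot_1$ norm of the last sum. The first term damps $\norm{D_S}$ at rate at least $|S|$. Since $2\varepsilon\le1/2$, the upper right derivative of $\norm D_1$ is at most $-\norm D_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
By \eqref{eq:ode} and \eqref{eq:eps}, $\norm{C'(0)}_1\le I^{O(1)}$. Lemma~\ref{lem:imaginary} therefore gives $\tau_0=O(\log(2I/\delta))$ such that $\norm{C(\tau)-C(\tau_0)}\le\delta/10$ for all $\tau\ge\tau_0$. Since
\[
e^{C(\tau)}\Omega=e^{C(\tau)-C(\tau_0)}e^{C(\tau_0)}\Omega,
\]
the normalized purifications at $\tau$ and $\tau_0$ are within $\delta/2$ of each other. The same holds in the limit $\tau\to\infty$. So we may assume that $\tau\le\tau_0$.

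All of the operators commute, and hence
\[
e^{C(\tau)}\Omega=\Bigl(\prod_\gamma e^{c_\gamma}\Bigr)e^{C^0}\Omega.
\]
The vector $e^{C^0}\Omega$ is a product vector, which we normalize site by site. We have $\norm{e^{c_\gamma}-\Id}\le2\norm{c_\gamma}$. By Lemma~\ref{lem:imaginary}, the gates $e^{c_\gamma}$ satisfy \eqref{eq:main} with $q^2$ in place of $q$. The proof of Theorem~\ref{thm:main} shows that the purification is a polymer state, and that $w_\gamma$ is determined by the at most $2^{|\gamma|}$ gates inside $\gamma$.

To compute these gates, let $C^U$ be the solution of \eqref{eq:ode} for the system restricted to $U$. It consists of the terms whose labels lie in $U$. By M\"obius inversion,
\[
c_\gamma=\sum_{U\subseteq\gamma}(-1)^{|\gamma\setminus U|}C^U\qquad(|\gamma|\ge2).
\]
We obtain $C^U$ by computing the restricted vector $e^{-\tau\widetilde H_U}\Phi_U$, dividing by its $\Omega$-coefficient, and taking the logarithm, which is a finite series in a nilpotent algebra. The coefficient is at least $e^{-B|U|}$ times the norm of the vector in absolute value, because $\norm{C^U}\le B|U|$. Thus polynomially many bits of precision suffice, and the weights are computable as Theorem~\ref{thm:polymer} requires.

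Apply that theorem with accuracy $\delta/2$. At each doubled site, measure the first copy in the prescribed basis and the second copy in the standard basis. Discarding the outcomes on the second copies gives the required sample.
\end{proof}

\end{document}
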